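# The complexity of counting planar graph homomorphisms with mixed signs and nonzero trace

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a complexity dichotomy theorem for counting planar graph homomorphisms with weights of both signs, on domains of every size. Let $M$ be an irreducible real symmetric matrix with nonzero trace in which no two rows are proportional; for example, $M$ may have full rank. Then computing $Z_M(G)$ on planar graphs is either polynomial time computable or #P-hard. The tractable matrices are the tensor products of Ising matrices with one Hadamard matrix that satisfies a commutation condition. The main new ingredient is a polynomial time algorithm for all these Hadamard matrices. It uses the Doplicher–Roberts theorem to rewrite the partition function as a quadratic Gauss sum over a finite abelian group.

## 1 Introduction

A real symmetric $q\times q$ matrix $M$ assigns to each multigraph $G$ the *partition function*
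$$Z_M(G)=\sum_{\sigma:V(G)\to[q]}\ \prod_{uv\in E(G)}M_{\sigma(u)\sigma(v)}.$$
On general graphs its complexity is completely understood. Dichotomy theorems were proved for 0-1 matrices [DG00], nonnegative matrices [BG05], real matrices [GGJT10] and complex matrices [CCL13]. The passage from nonnegative to real matrices brings in cancellation, and with it a new source of tractability: certain Hadamard matrices, whose partition functions are quadratic exponential sums.

Let $\text{Pl-GH}(M)$ denote the problem restricted to planar $G$. Here the FKT algorithm [Kas67] and Valiant's holographic algorithms [Val08] make further matrices tractable, in particular the Ising matrices
$$\mathrm{Is}(t)=\begin{pmatrix}1&t\\t&1\end{pmatrix}.$$
On the Boolean domain these algorithms account for everything that planarity adds to counting CSP [CF22]. Cai and Maran [CM23] began the classification for larger domains by settling all real matrices with $q=3$. Later work treated nonnegative full rank matrices with $q=4$ [CM24], and nonnegative matrices whose colors can be separated by planar gadgets [CMY26]. Recently Liu and Meng [LM26], and independently Cai and Tang [CT26], classified all nonnegative matrices.

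Hadamard matrices are the obstacle to going further. The hardness proof in [GGJT10] uses nonplanar gadgets to force the rows of a Hadamard matrix to form a group, and the algorithm relies on that group. Planar graphs see much less of a Hadamard matrix. For instance, they cannot distinguish two Hadamard graphs of the same order [MR20, ChM22, Gro22]. We therefore need an algorithm that does not assume a group structure on the colors.

We give such an algorithm, together with a matching hardness theorem. Call $M$ *twin-free* if no row is a multiple of another. We show that if $M$ is irreducible and twin-free and $\operatorname{tr}M\neq0$, then $\text{Pl-GH}(M)$ is #P-hard unless, up to a simultaneous permutation of rows and columns,
$$M=\mu\,H\otimes\mathrm{Is}(t_1)\otimes\cdots\otimes\mathrm{Is}(t_m),$$
where $H$ is a *permutable* Hadamard matrix with all diagonal entries $1$ (Definition 4.1). In that case the problem is in P-time (Theorem 7.1). There is no restriction on $q$ or on the signs of the entries. In particular, the theorem covers every full rank symmetric matrix with positive diagonal. It does not cover matrices of trace zero, which include the bipartite ones, or matrices with proportional rows.

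We now outline the proof. Section 3 starts from the nonnegative dichotomy and splits off the Ising factors. The key step shows that an Ising interaction in the wrong position yields a crossover gadget. What remains is a Hadamard matrix $H$.

In Section 4 we view planar graphs as circuits built from $H$. One planar gadget shows that the problem is #P-hard unless all conjugates of the diagonal algebra under these circuits permute with one another.

Sections 5 and 6 turn this condition into an algorithm. The condition makes the 4-cycle behave like a crossing of wires. The Doplicher–Roberts theorem [DR89] then gives a second model, in which the 4-cycle is an actual swap and each color space is a matrix algebra. In that model an edge is no longer a local operation: it acts on all wires to its left. We prove that it acts through a finite abelian group, with quadratic phases. The partition function becomes a Gauss sum over this group.

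Several tools are taken from earlier work. Distance kernels and the Wheatstone gadget appear in [LM26], and the entrywise logarithmic structure of realizable matrices in [CT26]. The link between planar homomorphism counts and tensor categories is due to Mančinska and Roberson [MR20]. Treating an edge as a crossing of two strands goes back to Jones's spin models [Jon89]. Commuting conditional expectations and permuting subalgebras come from subfactor theory; see [SW94].

## 2 Preliminaries

We write $A\circ B$ for the entrywise product, $|A|$ for the entrywise absolute value, and $\mathbf 1$ for the all-ones vector. *Positive* and *nonnegative* refer to entries. If $A$ has positive diagonal, its *normalization* is $A^\circ(x,y)=A(x,y)/\sqrt{A(x,x)A(y,y)}$. A *Hadamard matrix* here is a symmetric $\pm1$ matrix $H$ with $H^2=qI$; we allow $q=1$.

### 2.1 Model of computation

We follow [CM23, §2.1]. The matrix is fixed, arithmetic is exact in a fixed finitely generated field containing its entries, and reductions are polynomial time Turing reductions. For algebraic entries this is the usual model.

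For a finite set $\mathcal F$ of real $q\times q$ matrices, an instance of $\text{Pl-GH}(\mathcal F)$ is a planar directed multigraph with edges labelled by members of $\mathcal F$. A matrix $A$ is *available* (from $M$) if $\text{Pl-GH}(\mathcal F\cup\{A\})\le\text{Pl-GH}(\mathcal F)$ for every finite $\mathcal F\ni M$. Finitely many available matrices can be used together. Vertex weights are identified with diagonal matrices.

**Lemma 2.1.** The following matrices are available.

1. Scalar multiples of the matrix of a planar gadget with available edges and two terminals on the outer face.
2. For available $A$ and real $r$: the sign matrix of $A$, and the entrywise $r$-th power of $|A|$. Zero entries stay zero.
3. For available positive semidefinite $A$ and $r>0$: the power $A^r$.
4. Every member and every limit of a real analytic family $A(u)$ on a connected open set, provided $A(u)$ is available for all $u$ in a nonempty open subset.

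*Proof.* Item 1 is substitution. Items 2 and 3 are interpolation by thickening and by stretching, as in [CM23]. They apply because the maps involved are multiplicative on the nonzero entries and on the nonzero eigenvalues, respectively.

For item 4, let $\mathbf F$ be the field generated by the entries of $\mathcal F$. It is countable. So we can choose $u^*$ in the open subset such that every polynomial over $\mathbf F$ vanishing at $A(u^*)$ vanishes on the whole family. An instance with $\nu$ occurrences of $A$ has value $p(A)$, for a polynomial $p$ over $\mathbf F$ of degree at most $\nu$ in $q^2$ variables. Given $p(A(u^*))$, a linear system of polynomial size over $\mathbf F$ yields a polynomial $p'$ of degree at most $\nu$ with $p'(A(u^*))=p(A(u^*))$. Then $p'=p$ on the family and on its limits. ∎

### 2.2 Nonnegative matrices

We use the following part of the nonnegative dichotomy.

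**Theorem 2.2** ([LM26], Theorem 1.1 and its extension to real weights; see also [CT26]). Let $A$ be symmetric and nonnegative, and suppose $\text{Pl-GH}(A)$ is not #P-hard. Then each irreducible block of $A$ with a nonzero diagonal entry is, up to a permutation, of the form $aa^{\mathsf T}\otimes\mathrm{Is}(\rho_1)\otimes\cdots\otimes\mathrm{Is}(\rho_k)$. Here $a$ is a positive vector, $k\ge0$, and $0<\rho_i\ne1$.

A *cube structure* is a partition of $[q]$ into blocks, together with a surjection of each block $B$ onto a cube $\{0,1\}^{k_B}$. For $x,y$ in one block, let $x\oplus y$ be the set of coordinates in which their images differ, and put $d(x,y)=|x\oplus y|$. The *kernel* $N_t$ of the structure has entries $t^{d(x,y)}$ within blocks and $0$ between blocks. Theorem 2.2 attaches a cube structure to each nonnegative symmetric $A$ with positive diagonal to which it applies.

**Lemma 2.3.** Suppose $\text{Pl-GH}(M)$ is not #P-hard.

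1. If $A$ is available, symmetric and nonnegative with positive diagonal, then the kernel of its cube structure is available for every real $t$.
2. Suppose a kernel $N_t$ is available. Let $C$ be available, symmetric, positive within the blocks and zero between them. Suppose $C^\circ(x,y)$ depends only on the block and the images of $x,y$. Then on each block $\log C^\circ(x,y)=\sum_{i\in x\oplus y}f_i$ for some reals $f_i$.

*Proof.* (1) Normalize $A$, square it, take the $s$-th matrix power, and normalize again. The Ising parameters become $\gamma_is+O(s^2)$ with $\gamma_i>0$. For $0<t<1$, take the entrywise power $\log t/\log s$ and let $s\to0$. Every parameter tends to $t$. Lemma 2.1(4) gives this limit, and then all real $t$.

(2) Apply Theorem 2.2 to $C^\circ\circ N_t$ for a small $t>0$. On a block, $-\log(C^\circ\circ N_t)$ is a weighted Hamming metric on the $2^{k}$ image points, for some identification of these points with the $k$-cube. When $t$ is small, no point lies metrically between two points with $d=1$. Such pairs are therefore edges of the new cube. Both cubes have the same number of edges, so they coincide. ∎

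We refer to the conclusion of part 2 as *additivity*.

## 3 Reduction to Hadamard matrices

Throughout this section $M$ is irreducible and twin-free, $M$ has a nonzero diagonal entry, and $\text{Pl-GH}(M)$ is not #P-hard. By Theorem 2.2, $|M|$ is positive. Let $S$ be the sign matrix of $M$.

### 3.1 Classes

Among the available positive symmetric matrices choose $P$ with the largest number of classes of proportional rows. We call these simply the *classes*. By Theorem 2.2 they all have the same size $r$, and they form a cube $\{0,1\}^m$. Let $P_t=(t^{d(x,y)})$ be its kernel. Thus $P_0$ is the indicator matrix of lying in the same class.

Let $P'$ be any available positive symmetric matrix. For generic $\tau$, two rows of $P\circ P'^{\circ\tau}$ are proportional only if they are proportional in both $P$ and $P'$. By maximality, rows of $P'$ in the same class are proportional. So $P'^\circ$ depends only on the classes, and it is additive. Applying this to $|M|$, and using that $M$ is twin-free, we obtain:

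$$\text{distinct rows of }S\text{ in the same class are not equal up to sign.}\tag{3.1}$$

**Lemma 3.1.** Every available nonnegative diagonal matrix $w$ has the same sum on each class.

*Proof.* Assume $w\ne0$, and let $u$ be the diagonal matrix with diagonal $P_{1/2}w\mathbf 1$. It is available, has positive diagonal, and is constant on each class. By Theorem 2.2, the matrix $uP_{1/2}u$ has the same multiset of diagonal entries on every class. So $u$ is constant. Since $\mathrm{Is}(1/2)^{\otimes m}$ is invertible, the class sums of $w$ are equal. ∎

### 3.2 A crossover gadget

**Lemma 3.2.** Let $A$ be available, symmetric and nonnegative, with positive diagonal. Suppose $A$ vanishes between different classes and $A^\circ(x,y)<1$ for $x\ne y$. Then $A$ is diagonal.

*Proof.* Suppose not. Each block of $A$ is a cube contained in one class; let $N_t$ be the kernel. Let $k\ge1$ be the largest dimension of a block, and let $\Lambda$ be the union of the blocks of dimension $k$. The row sums of $N_{1/2}$ are $(3/2)^{k_B}$. Taking large powers shows that the indicator of $\Lambda$ is available.

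Put $\varphi_{zw}(x)=S_{xz}S_{xw}$, and consider the Wheatstone gadget
$$\Psi_t(x,y)=\sum_{z,w\in\Lambda}N_t(z,w)\,\varphi_{zw}(x)\,\varphi_{zw}(y).$$
For $0\le t<1$ the matrix $N_t$ is positive definite, so $\Psi_t$ is positive. Its diagonal is constant, and $\Psi_t^\circ$ is additive. Comparing terms of first order in $t$ gives constants $\gamma_i$ such that
$$\sum_{zw}[\varphi_{zw}(x)\ne\varphi_{zw}(y)]=\sum_{i\in x\oplus y}\gamma_i,$$
where $zw$ ranges over the cube edges in $\Lambda$.

Hence each $\varphi_{zw}$ depends only on the class, and its cut satisfies the triangle inequality with equality along every geodesic of $\{0,1\}^m$. By (3.1) it is not constant, so it changes along some edge, say in direction $i$. Equality along geodesics then makes it constant on both sides of coordinate $i$. Thus $\varphi_{zw}(x)=\pm(-1)^{x_i}$.

Label the edge $zw$ by this $i$. In a square of a block, the product of the four functions $\varphi$ is $1$, and adjacent edges have different labels by (3.1). So opposite edges have the same label. The $k$ directions of a block $B$ therefore correspond to a set $F_B$ of $k$ coordinates. Summing over $B$ gives
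$$\Psi^\circ_t(x,y)=\mathbb E_B\,s^{|F_B\cap(x\oplus y)|},\qquad s=\frac{1-t}{1+t},$$
where $B$ is a uniformly random block in $\Lambda$. By additivity the events $i\in F_B$ are pairwise uncorrelated. Since $|F_B|$ is constant, each event has variance zero. So all $F_B$ equal one set $F$.

Call the restriction of the class of $x$ to $F$ its *type*. The matrix $\Psi_t^\circ$ is the interaction $\mathrm{Is}(s)^{\otimes k}$ on types, and $\Psi_1^\circ$ is the indicator of equal type.

Take a 4-cycle $x,z,x',w$ with edges $S$. Add a chord $N_1$ between $z$ and $w$, restrict $z$ to $\Lambda$, and attach a terminal to each of the four vertices by an edge $\Psi_1^\circ$. If the terminals have types $a,b,a',b'$ in cyclic order, the value is
$$[b=b']\sum_{\substack{x\text{ of type }a\\ x'\text{ of type }a'}}\ \sum_{\substack{B\subseteq\Lambda\\ B\text{ of type }b}}\Big(\sum_{z\in B}S_{xz}S_{x'z}\Big)^2 .$$
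The innermost sum is $\pm2^k$ if $a=a'$, and $0$ otherwise. By Lemma 3.1 the number of blocks of type $b$ in $\Lambda$ does not depend on $b$. So the gadget is a positive constant times $[a=a'][b=b']$.

Placing this gadget at each crossing of a drawing reduces the evaluation of $Z_{\mathrm{Is}(s)^{\otimes k}}$ on arbitrary graphs to $\text{Pl-GH}(M)$. For $0<s<1$ that problem is #P-hard, because the matrix is positive and has rank greater than one [BG05]. This is a contradiction. ∎

**Corollary 3.3.** The diagonal block $K_s$ of $S$ on each class $s$ is a Hadamard matrix. Every available diagonal matrix with positive diagonal is scalar.

*Proof.* Put $S_t=S\circ P_t$, and let $w$ be such a diagonal matrix. For $t>0$, the matrix $|P_0\circ(S_twS_t)|$ satisfies the hypotheses of Lemma 3.2, by (3.1). So it is diagonal. Letting $t\to0$ shows that $K_sw_sK_s$ is diagonal, where $w_s$ is the restriction of $w$ to the class $s$. Its diagonal entries all equal $\operatorname{tr}w_s$.

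Taking $w=I$ proves the first claim. Then $w_s$ is scalar for every $s$, and Lemma 3.1 proves the second. ∎

### 3.3 The tensor decomposition

**Theorem 3.4.** Up to a permutation,
$$M=\mu\,H\otimes\mathrm{Is}(t_1)\otimes\cdots\otimes\mathrm{Is}(t_m),$$
where $\mu\neq0$, $H$ is a Hadamard matrix, and $t_i\notin\{0,1,-1\}$. Moreover $\text{Pl-GH}(H)\le\text{Pl-GH}(M)$.

*Proof.* Put $B_t=S_0S_t/r$. Its diagonal blocks are identity matrices. Since $K_s$ is Hadamard, each column of its block $(s,s')$ has norm $|t|^{d(s,s')}$.

Let $C=(B_t\circ B_t)(B_t\circ B_t)^{\mathsf T}$ for a small $t>0$. By Lemma 3.2, $P_0\circ C$ is diagonal. By Theorem 2.2, $C$ is positive on each of its blocks. So each block of $C$ meets each class at most once. The support of column $y$ of $B_t$ contains $y$, meets every class, and lies in one block of $C$. Hence the blocks of $C$ are transversals of the classes.

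Name the colors $(s,b)$, where $s$ is the class and $b\in[r]$ is the block. Then $B_t$ vanishes between blocks, and on block $b$ it has entries $\varepsilon_b(s,s')t^{d(s,s')}$, with signs satisfying $\varepsilon_b(s,s)=1$. Since $S=S_0B_1$,
$$S\big((s,a),(s',b)\big)=K_s(a,b)\,\varepsilon_b(s,s').\tag{3.2}$$
Also $|B_t|$ is the kernel $N_t$ of these blocks.

We now determine the signs. Write $[x,y]$ for the subcube spanned by $x$ and $y$, and omit the subscript $b$. The limits as $t\to0$ of $(B_tB_t)\circ N_{1/t}$ and $(B_{\lambda t}N_t)\circ N_{1/t}$ are available. On each block they are
$$\alpha(x,y)=\sum_{z\in[x,y]}\varepsilon(x,z)\varepsilon(z,y),\qquad \beta_\lambda(x,y)=\sum_{z\in[x,y]}\varepsilon(x,z)\lambda^{d(x,z)}.$$

The matrix $|\alpha\circ\alpha^{\mathsf T}|$ equals $4$ on cube edges. By Theorem 2.2 it is positive on each block, and by additivity it equals $4^{d(x,y)}$. So all terms of $\alpha(x,y)$ are equal:
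$$\varepsilon(x,z)\varepsilon(z,y)=\varepsilon(x,y)\qquad(z\in[x,y]).\tag{3.3}$$

Next let $x,x',y,x''$ be a square. Additivity of $\beta_\lambda\circ\beta_\lambda^{\mathsf T}$ for small $\lambda$ shows that the polynomial
$$\beta_\lambda(x,y)=1+\lambda\big(\varepsilon(x,x')+\varepsilon(x,x'')\big)+\lambda^2\varepsilon(x,y)$$
divides a product of factors $1\pm\lambda$. This forces $\varepsilon(x,y)=\varepsilon(x,x')\varepsilon(x,x'')$. With (3.3) we get $\varepsilon(x',y)=\varepsilon(x,x'')$.

So the sign of the edge leaving $s$ in direction $i$ is a function $\eta_i(b,s_i)$. For small $t$ the vector $B_t\mathbf 1$ is positive, hence constant by Corollary 3.3. Thus $\sum_i\eta_i(b,s_i)$ is constant. It follows that $\eta_i=\eta_i(b)$, and by (3.3),
$$\varepsilon_b(s,s')=\prod_{i\in s\oplus s'}\eta_i(b).$$

For small $\lambda$, the matrix $P_0\beta_\lambda P_0$ is positive and symmetric, with entries $\sum_b\prod_{i\in x\oplus y}(1+\lambda\eta_i(b))$. By additivity the functions $\eta_i(b)$ are pairwise uncorrelated for uniform $b$. Their sum is constant, so each of them is constant.

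Now (3.2) and the symmetry of $S$ show that all $K_s$ equal one matrix $H$. The diagonal of $|M|$ is constant by Corollary 3.3, and $|M|^\circ$ is additive. This gives the stated form, with $t_i\ne\pm1$ because $M$ is twin-free.

Finally, $S\circ(P_0B_1P_0)/r$ is the tensor product of $H$ with an all-ones matrix. Its partition function is $2^{m|V(G)|}Z_H(G)$. ∎

**Corollary 3.5.** If $H$ is a Hadamard matrix and $\text{Pl-GH}(H)$ is not #P-hard, then every positive symmetric matrix available from $H$ has rank one.

*Proof.* Apply this section to $M=H$. All entries of $H$ have the same absolute value, so $m=0$ and there is only one class. ∎

## 4 Hardness of Hadamard matrices

Fix a Hadamard matrix $H$ of order $q$. Let $V=\mathbb C^q$, with standard basis $(e_x)$, and put $D_a=\operatorname{diag}(H_{a1},\dots,H_{aq})$.

Consider a row of *sites* $0,1,\dots,N$, each carrying a copy of $V$. Let $h_l$ be $H/\sqrt q$ acting on site $l$. Let $c_l$ be the diagonal operator on sites $l-1,l$ with entries $H_{x_{l-1}x_l}$. A *circuit* is a product of these orthogonal involutions.

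Write $\mathcal D_l$ for the algebra of diagonal operators on site $l$, and $\mathcal E_j$ for the algebra of all operators on the sites $0,\dots,j-1$. For a unital $*$-algebra $\mathcal B$, let $\Delta_{\mathcal B}$ be the Hilbert–Schmidt orthogonal projection onto its commutant. It is the average of the maps $\operatorname{Ad}u:x\mapsto uxu^*$ over the unitaries $u\in\mathcal B$.

**Definition 4.1.** $H$ is *permutable* if, for every $N$ and every circuit $C$, the projections $\Delta_{\mathcal D_0}$ and $\Delta_{C\mathcal D_0C^{-1}}$ commute.

For example, let $H_{xy}=(-1)^{\omega(x,y)+f(x)+f(y)}$ on $\mathbb F_2^{2k}$, with $\omega$ symplectic and $f$ quadratic. Then every conjugate of $\mathcal D_0$ is spanned by Pauli operators, so $H$ is permutable.

**Theorem 4.2.** If $H$ is not permutable, then $\text{Pl-GH}(H)$ is #P-hard.

*Proof.* Suppose the problem is not #P-hard, and fix a circuit $C$. Let $u_a$ be $D_a$ on site $0$, and put $v_a=Cu_aC^{-1}$. The rows of $H$ are orthogonal, so the two projections are $\Delta=\mathbb E_a\operatorname{Ad}u_a$ and $\Delta'=\mathbb E_a\operatorname{Ad}v_a$. Define
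$$\Gamma(x,y)=\mathbb E_{a,b,c}\big(\operatorname{tr}(v_xv_yu_av_bu_c)\big)^2=\operatorname{Tr}\big(\operatorname{Ad}(v_xv_y)\,\Delta\Delta'\Delta\big).$$

This is a planar gadget. Indeed, the trace of a circuit is, up to a scalar, the partition function of a graph drawn in an annulus with site $0$ along the outer rim. Each factor $u$ adds an edge from site $0$ to a vertex on that rim. So the trace is a graph in a disc with $x,y,a,b,c$ on the boundary. Gluing two mirror copies along these five vertices gives a graph on the sphere in which $x$ and $y$ share a face.

The matrix $\Gamma$ is symmetric, since the $v_a$ commute. It is positive, because $(v_xv_y)^{-1}$ lies in the span of the $v_b$, and hence in the span of the products $u_av_bu_c$.

Put $\Pi=\Delta\Delta'\Delta$. The diagonal entries of $\Gamma$ equal $\operatorname{Tr}\Pi$, and the average of all its entries is $\operatorname{Tr}(\Delta'\Pi)=\operatorname{Tr}\Pi^2$. By Corollary 3.5, $\Gamma$ is constant, so $\operatorname{Tr}\Pi=\operatorname{Tr}\Pi^2$. As $0\preceq\Pi\preceq1$, the operator $\Pi$ is a projection. Therefore $\Delta$ and $\Delta'$ commute. ∎

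For the rest of this section, and in Sections 5 and 6, $H$ is permutable. A *left algebra* is an algebra generated by conjugates of $\mathcal D_0$ under circuits. The *slices over $\mathcal X$* of an operator $T$ on $\mathcal X\otimes\mathcal Y$ are the operators $(\langle\xi|\otimes1)T(|\eta\rangle\otimes1)$ on $\mathcal Y$.

**Lemma 4.3.**

1. The algebras $\mathcal E_{j+1}$ and $\mathcal E_j\otimes\mathcal D_j$ are left algebras.
2. Two left algebras $\mathcal B,\mathcal C$ generate the algebra $\operatorname{span}\mathcal{BC}$, of dimension at most $\dim\mathcal B\cdot\dim\mathcal C$. In particular, the slices of $\mathcal B$ over site $0$ span a space of dimension at most $\dim\mathcal B$.
3. If $\mathcal B$ is a conjugate of some $\mathcal E_j$ under a circuit, then the normalized partial trace over site $N$ maps $\mathcal B$ into itself.

*Proof.* (1) The algebras $\mathcal D_j$ and $h_j\mathcal D_jh_j$ generate all operators on site $j$. The algebras $\mathcal E_j$ and $c_j\mathcal E_jc_j$ generate $\mathcal E_j\otimes\mathcal D_j$. Now use induction.

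(2) Each of $\Delta_{\mathcal B}$ and $\Delta_{\mathcal C}$ is a product of members of one commuting family of projections, so they commute. The Kraus operators of $\Delta_{\mathcal B}\Delta_{\mathcal C}$ span $\mathcal{BC}$, and those of $\Delta_{\mathcal C}\Delta_{\mathcal B}$ span $\mathcal{CB}$. The span of the Kraus operators depends only on the map. So the two spans agree and form an algebra. For the last claim take $\mathcal C=\mathcal E_1$.

(3) Reverse the order of the sites. The commutant of $\mathcal B$ and the full algebra of site $N$ then become left algebras. So the projections onto $\mathcal B$ and onto $\mathcal E_N$ commute. ∎

Define
$$F_x=D_xHD_x/\sqrt q,\qquad Q(a,b,c,d)=\sum_wH_{wa}H_{wb}H_{wc}H_{wd}.$$

**Lemma 4.4.** If $\operatorname{tr}H\ne0$, then the diagonal of $H$ is constant. In that case the matrices $F_x$ commute, and
$$Q(a,b,c,d)\ne0\ \Longrightarrow\ H_{ab}H_{bc}H_{cd}H_{da}=1.\tag{4.1}$$

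*Proof.* The $F_x$ are symmetric involutions, and they are mutually orthogonal in the Hilbert–Schmidt inner product. Let $\mathcal K$ be their span.

We have $c_1h_1c_1=\sum_x|x\rangle\langle x|\otimes F_x$. Conjugate $h_0\mathcal D_0h_0$ by this circuit. The slices of the result over site $0$ span $\operatorname{span}\{F_xF_y\}$. By Lemma 4.3(2) this space has dimension at most $q$, so it equals $F_x\mathcal K$ for every $x$. Hence $\mathcal K$ is closed under triple products.

Let $\delta=\operatorname{diag}(H_{11},\dots,H_{qq})$. Since $\sum_xF_x=\sqrt q\,\delta$, the matrix $F_xF_y\delta$ lies in $\mathcal K$ and is therefore symmetric. Direct computation gives
$$(F_xF_y)_{ab}=H_{xa}H_{yb}\,Q(x,y,a,b)/q.$$
So $Q(x,y,a,b)\ne0$ implies $H_{xa}H_{ay}H_{yb}H_{bx}=\delta_a\delta_b$. Exchanging the pairs $(x,y)$ and $(a,b)$ shows that this product also equals $\delta_x\delta_y$.

If $\delta_x\ne\delta_y$ for some $x,y$, then the orthogonal matrix $F_xF_y$ exchanges the two eigenspaces of $\delta$, and $\operatorname{tr}H=0$. Otherwise $\delta=\pm I$. Then (4.1) holds and $F_xF_y$ is symmetric, so $F_x$ and $F_y$ commute. ∎

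## 5 The structure of permutable matrices

In this section and the next, $H$ is permutable, $q>1$, and $H_{xx}=1$ for all $x$.

### 5.1 A crossing

Let $X=c_1h_0h_1c_1$, an orthogonal involution on $V\otimes V$. Its entry from $(a,b)$ to $(a',b')$ is the 4-cycle $H_{ab}H_{aa'}H_{bb'}H_{a'b'}/q$.

Let $X_k:V\otimes V^{\otimes k}\to V^{\otimes k}\otimes V$ apply $X$ successively to $k$ adjacent pairs, from left to right. Call a linear map $f:V^{\otimes k}\to V^{\otimes l}$ *natural* if
$$X_l(1\otimes f)=(f\otimes1)X_k.$$
Natural maps are closed under linear combinations, composition, tensor products and adjoints. Let $\mathsf m(e_x\otimes e_y)=[x=y]e_x$. The vector $\mathsf m^*\mathbf 1$ is the *cup*.

**Lemma 5.1.** The maps $\mathbf 1$, $\mathsf m$ and $X$ are natural. Moreover $X$ fixes the cup, the partial trace of $X$ is the identity, and $\mathsf mX\mathsf m^*=\mathbf 1\mathbf 1^{\mathsf T}/q$.

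*Proof.* Everything except the naturality of $X$ follows by substituting $H^2=qI$ and $H_{xx}=1$.

A 4-cycle is the product of two triangles sharing a diagonal. So $X$ is built from $\mathbf 1$, $\mathsf m$, their adjoints, and the triangle
$$\tau(e_x)=\sum_{b,c}H_{xb}H_{bc}H_{cx}\,e_b\otimes e_c.$$
It remains to show that $\tau$ is natural. The entry of $(\tau\otimes1)X$ from $(u,x)$ to $(b,c,v)$ is
$$H_{ux}H_{xv}H_{bc}\,Q(u,v,b,c)/q.$$
The same entry of $X_2(1\otimes\tau)$ is
$$q^{-1/2}H_{ub}H_{cv}H_{ux}H_{xv}\sum_wH_{wb}H_{wc}\,(F_xF_wF_x)_{uv}.$$
By Lemma 4.4, $F_xF_wF_x=F_w$. So the second entry is $H_{ux}H_{xv}H_{ub}H_{cv}H_{uv}\,Q(u,v,b,c)/q$. The two entries agree by (4.1). ∎

### 5.2 A second model

Lemma 5.1 says that the natural maps form a symmetric C\*-tensor category with duals, simple unit and trivial twist. The Doplicher–Roberts theorem [DR89] gives such a category a faithful symmetric $*$-functor to finite dimensional Hilbert spaces. Any two unitary fiber functors are linked by a unitary with entries in a nonzero C\*-algebra [BDV06, Theorem 3.9]. Choosing an irreducible representation of that algebra, we obtain the following statement.

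**Theorem 5.2** ([DR89, BDV06]). There are a finite dimensional Hilbert space $\hat V$, a Hilbert space $\mathcal H\neq0$, a unitary $\Phi:V\otimes\mathcal H\to\mathcal H\otimes\hat V$, and a linear assignment $f\mapsto\hat f:\hat V^{\otimes k}\to\hat V^{\otimes l}$ on natural maps, with these properties.

1. The assignment preserves composition, tensor products and adjoints, and $\hat X$ is the swap.
2. Let $\Phi_k:V^{\otimes k}\otimes\mathcal H\to\mathcal H\otimes\hat V^{\otimes k}$ be the composite of $k$ copies of $\Phi$. Then $\Phi_l(f\otimes1)=(1\otimes\hat f)\Phi_k$.
3. The entries of $\Phi$ and their adjoints act irreducibly on $\mathcal H$.

For any operator $x$ on $V^{\otimes k}$, put $x^\Phi=\Phi_k(x\otimes1)\Phi_k^*$. This defines an injective $*$-homomorphism. It satisfies $(x\otimes1_V)^\Phi=x^\Phi\otimes1$, and $x^\Phi=1\otimes\hat x$ if $x$ is natural. Since cups are natural, it commutes with the partial trace over the last site.

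The maps $\hat{\mathsf m}$ and $\hat{\mathbf 1}$ make $\hat V$ a special symmetric $*$-Frobenius algebra. Such an algebra is a direct sum of matrix algebras $M_d$, with inner products $d\operatorname{tr}(a^*b)$ [Vic11]. The operator $\hat{\mathsf m}\hat X\hat{\mathsf m}^*$ is the projection onto the center, and its trace is $1$ by Lemma 5.1. Hence
$$\hat V=M_n,\qquad q=n^2.$$

Write $\hat V=L\otimes R$, where $L=\mathbb C^n$ carries left multiplication and $R=\mathbb C^n$ carries right multiplication. Site $l$ thus consists of two *strands*, $L_l$ and $R_l$. We regroup the row as
$$\underbrace{\mathcal H\otimes L_0}_{\mathcal H'}\otimes\underbrace{R_0\otimes L_1}_{W_1}\otimes\underbrace{R_1\otimes L_2}_{W_2}\otimes\cdots\otimes R_N,$$
and call the $W_l$ *links*. Each link is a copy of $W=R\otimes L$. We record three facts.

**(F1)** With matrix units $E_{ij}$, we have $\hat{\mathsf m}^*(x)=\frac1n\sum_{i,j}xE_{ij}\otimes E_{ji}$. So $\hat{\mathsf m}^*$ inserts a new link carrying the vector $\frac1n\sum_je_j\otimes e_j$.

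**(F2)** The circuit $T_l=c_lh_lc_l$ equals $n(\mathsf m\otimes1)(1\otimes X)(\mathsf m^*\otimes1)$ on sites $l-1,l$. So it is natural, and by (F1), $\hat T_l$ swaps $R_{l-1}$ and $R_l$. Symmetrically, $T'_l=c_{l+1}h_lc_{l+1}$ is natural, and $\hat T'_l$ swaps $L_l$ and $L_{l+1}$. Circuits therefore realize all permutations of the $L$-strands and all permutations of the $R$-strands.

**(F3)** If $x\in\mathcal E_j\otimes\mathcal D_j$, then $x^\Phi$ acts only on $\mathcal H',W_1,\dots,W_j$. Indeed, $x$ commutes with merging a further site into site $j$ by $\mathsf m$. So $x^\Phi$ commutes with right multiplication on site $j$.

**Lemma 5.3.** Let $\mathcal B$ be a left algebra.

1. The slices of $\mathcal B^\Phi$ over $\mathcal H$ span a $*$-algebra $\hat{\mathcal B}$, and $\dim\hat{\mathcal B}=\dim\mathcal B$.
2. Let $Y$ be a set of strands with as many $L$'s as $R$'s, or with one more $L$. There is a left algebra $\mathcal M_Y$ with $\hat{\mathcal M}_Y=\operatorname{End}(Y)$.
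3. For such $Y$, the slices of $\hat{\mathcal B}$ over $Y$ span a space of dimension at most $\dim\mathcal B$.

*Proof.* (1) Suppose $\mathcal B$ acts on $k$ sites. The algebra $X_k^*(\mathcal B\otimes1)X_k$ is a left algebra on $k+1$ sites. Its slices over site $0$ include $\mathcal B$, because $X_k(\mathbf 1\otimes v)=v\otimes\mathbf 1$. By Lemma 4.3(2), they span exactly $\mathcal B$.

Identify operators on $V^{\otimes k}$ with vectors in $V^{\otimes2k}$ by means of nested cups. Under this identification, the maps sending $x$ to the slices of $X_k^*(x\otimes1)X_k$ are the entries of $X_{2k}$. So the unitary $X_{2k}$ maps $V\otimes\mathcal B$ onto $\mathcal B\otimes V$. This means that the orthogonal projection $p$ onto $\mathcal B$ is natural.

Let $\hat{\mathcal B}$ be the range of $\hat p$. It has the same dimension as $\mathcal B$, since traces are preserved. It is an algebra, since multiplication of operators is built from cups and their adjoints. The unitary $\Phi_{2k}$ maps $\mathcal B\otimes\mathcal H$ onto $\mathcal H\otimes\hat{\mathcal B}$, and it sends $x\otimes\xi$ to $x^\Phi$ applied to $\xi$ and the cups. So $\hat{\mathcal B}$ is the span of the slices, and in particular it is closed under adjoints.

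(2) For an initial segment of strands take $\mathcal E_j$ or $\mathcal E_j\otimes\mathcal D_j$, and compare dimensions using (F3). For other sets conjugate by the circuits in (F2).

(3) Let $\mathcal C$ be generated by $\mathcal B$ and $\mathcal M_Y$. Then $\hat{\mathcal C}$ contains $\operatorname{End}(Y)$ tensored with the span of the slices. By Lemma 4.3(2), $\dim\hat{\mathcal C}\le\dim\operatorname{End}(Y)\cdot\dim\mathcal B$. ∎

We will also use the following observation.

**(F4)** The slices of $\mathcal E_2^\Phi$ over $R_0,L_1,R_1$ act irreducibly on $\mathcal H'$. The slices of $\hat T'_0$ give all operators on $L_0$. The operators $|v\rangle\langle\mathbf 1|$ on site $0$ then give the entries of $\Phi$.

### 5.3 A finite group

The gates $c_l$ need not be natural. We study them through the involutions
$$J_i=c_1c_2\cdots c_i .$$
Let $\vartheta$ be the swap on $W=\mathbb C^n\otimes\mathbb C^n$. Put $\mathsf G_0=\{\bar g\otimes g:g\in U(n)\}$ and $\mathsf G=\mathsf G_0\cup\vartheta\mathsf G_0$. Both are compact groups.

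**Lemma 5.4.** There are a finite group $K\subset\mathsf G$, a subset $\Sigma\subseteq K\cap\vartheta\mathsf G_0$, and nonzero operators $b_k$ on $\mathcal H'$ such that, for all $i$,
$$J_i^\Phi=\sum_{k\in\Sigma}b_k\otimes k^{\otimes i}.$$

*Proof.* By (F3), $J_i^\Phi$ acts on $\mathcal H'\otimes W^{\otimes i}$. Let $\mathcal N_i$ be the span of its slices over $\mathcal H'$. This space is closed under adjoints.

*The slices are functionals on $\mathsf G$.* For $1\le l<i$ we have $J_iT_lJ_i=T'_l$. Also $J_{i+1}\mathsf m^*=\mathsf m^*J_i$ at each of the sites $0,\dots,i$, because $H_{xx}=1$. By (F1) and (F2), the operators $\vartheta^{\otimes i}J_i^\Phi$ therefore commute with permutations of the $L$-strands, with permutations of the $R$-strands, and with the insertion and contraction of links. By the first fundamental theorem of invariant theory, these maps generate all $\mathsf G_0$-equivariant maps between tensor powers of $W$.

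Let $\mathcal O$ be the algebra of functions on $\mathsf G$ spanned by the entries of the matrices $k^{\otimes i}$. By Tannaka–Krein duality, each pair $\xi,\eta\in\mathcal H'$ determines a linear functional on $\mathcal O$, supported on $\vartheta\mathsf G_0$. Applied entrywise to $k^{\otimes i}$, this functional gives the $(\xi,\eta)$ slice of $J_i^\Phi$, for every $i$.

Let $\mathcal N$ be the span of these functionals. Let $\mathfrak K$ be the unital $*$-algebra that they generate under convolution. Its image in $\operatorname{End}(W^{\otimes i})$ is the algebra generated by $\mathcal N_i$.

We have $J_{i+1}=c_1(1_V\otimes J_i)$, and $(1_V\otimes J_i)^\Phi$ is obtained from $J_i^\Phi$ by conjugating with $\Phi$ on site $0$. So the slices of $J_{i+1}^\Phi$ over $\mathcal H'\otimes W_1$ lie in $\mathcal N_i$. Thus the annihilator of $\mathcal N$ in $\mathcal O$ is an ideal.

*The algebra $\mathfrak K$ is finite dimensional.* Fix $i\geq2$ and let $Y=\{L_0,R_i,L_{i+1},R_{i+1}\}$. The algebra $\mathcal C$ generated by $\mathcal M_Y$ and $J_i\mathcal M_YJ_i$ has dimension at most $q^8$. So $\hat{\mathcal C}=\operatorname{End}(Y)\otimes\mathcal Q$, for a $*$-algebra $\mathcal Q$ of dimension at most $q^4$.

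It follows that $J_i^\Phi(a\otimes1)J_i^\Phi\in B(\mathcal H')\otimes\mathcal Q$ whenever $a$ is a slice of $\mathcal M_Y^\Phi$ over $R_i,L_{i+1},R_{i+1}$. The operators $a$ with this property form a von Neumann algebra. By (F4) it is all of $B(\mathcal H')$. Taking $a$ of rank one gives $\mathcal N_i\mathcal N_i\subseteq\mathcal Q$.

Let $\mathcal Q_0$ and $\mathcal Q_1$ be the spans of the products of an even and an odd number of elements of $\mathcal N_i$. Then $\mathcal Q_0\subseteq\mathcal Q$, and
$$\begin{pmatrix}\mathcal Q_0&\mathcal Q_1\\\mathcal Q_1&\mathcal Q_0\end{pmatrix}$$
is a finite dimensional C\*-algebra. In each simple summand the off-diagonal corner has dimension $dd'\le(d^2+d'^2)/2$. Hence $\dim\mathcal Q_1\le\dim\mathcal Q_0$. Since $i$ was arbitrary, $\dim\mathfrak K\le2q^4$.

*Conclusion.* Now $\mathcal N$ is a finite dimensional subcoalgebra of the dual of $\mathcal O$. So $\mathfrak K$ is a finite dimensional bialgebra, and it defines a finite subgroup scheme of the complexification of $\mathsf G$. In characteristic zero this scheme is reduced [Wat79, §11.4]. Thus $\mathfrak K=\mathbb C[K]$ for a finite group $K$, with $|K|\le2q^4$.

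The group $K$ is closed under adjoints. For $k\in K$, the positive definite operator $k^*k$ has finite order, so $k$ is unitary. Hence $K\subset\mathsf G$. Expanding the slices in the basis $K$ gives the formula. ∎

Distinct elements of $K$ are not proportional, since they all fix $\sum_je_j\otimes e_j$. So the operators $k^{\otimes i}$, $k\in K$, are linearly independent when $i\ge|K|$. In particular, $J_i=J_i^*$ gives $\Sigma=\Sigma^{-1}$ and $b_k^*=b_{k^{-1}}$.

### 5.4 The group is abelian

For $a\in\mathsf G_0$, let $\rho(a)\in U(n)$ be a lift, so that $a=\overline{\rho(a)}\otimes\rho(a)$.

**Theorem 5.5.** There are a finite abelian group $\mathsf A\subset\mathsf G_0$, an element $k_0\in\vartheta\mathsf G_0$, and unitaries $w$ and $u_a$ ($a\in\mathsf A$) on $\mathcal H'$, with the following properties.

1. For all $i$, $\ J_i^\Phi=|\mathsf A|^{-1/2}\sum_{a\in\mathsf A}wu_a\otimes(k_0a)^{\otimes i}$.
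2. $k_0$ normalizes $\mathsf A$, and $k_0^2\in\mathsf A$.
3. $u_{ga}=\psi(g,a)\,u_gu_a$, where $\psi$ is a character in each variable.
4. $\operatorname{tr}\rho(a)=0$ for all $a\ne1$ in $\mathsf A$.

*Proof.* **Step 1: the operators $b_k$.** Say that an operator $p$ on $\mathcal H'$ *implements* $a\in\mathsf G_0$ if $p\otimes a^{\otimes j}$ commutes with $\mathcal E_j^\Phi$ for every $j$. Products and adjoints of implementers implement the corresponding products and inverses. By (F4), only scalars implement $1$. So a nonzero implementer of $a$ is a multiple of a unitary, and it is unique up to a scalar.

For $x\in\mathcal E_j$, the operator $x'=J_ixJ_i$ is the same for all $i\ge j$, and it lies in $\mathcal E_j\otimes\mathcal D_j$. Take $i$ large and use linear independence. We get
$$(b_k\otimes k^{\otimes j})\,x^\Phi=x'^\Phi\,(b_k\otimes k^{\otimes j})\qquad(k\in\Sigma).$$
Hence $b_k^*b_{k'}$ implements $k^{-1}k'$. In particular, each $b_k$ is a multiple of a unitary.

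Fix $k_0\in\Sigma$, and let $w$ be the unitary that is a positive multiple of $b_{k_0}$. Let $K_0$ be the group generated by $k_0^{-1}\Sigma$. For $a\in K_0$ put $p_a=w^*b_{k_0a}$, with $p_a=0$ if $k_0a\notin\Sigma$. Each $a\in K_0$ has a unitary implementer $\pi(a)$, and we take $\pi(1)=1$. Define scalars $\gamma(g,a)$ and group algebra elements $\Theta_g$ by
$$p_{ga}p_a^*=\gamma(g,a)\pi(g),\qquad \Theta_g=\sum_{a}\gamma(g,a)\,a^{-1}\in\mathbb C[K_0].$$

Unitarity of $J_i$ gives $\sum_gp_{ga}^*p_{ga'}=[a=a']$. Also $\overline{\gamma(g,a)}\gamma(g,a')=p_ap_{ga}^*p_{ga'}p_{a'}^*$. Therefore
$$\sum_g\Theta_g^*\Theta_g=1.\tag{5.1}$$

**Step 2: a rank inequality.** Let $i=2|K|$, and let $Y$ consist of the strands of the sites $i+1,\dots,i+s$. The group $K_0$ acts on each site of $Y$ by $\rho\otimes\bar\rho$, and hence on $\operatorname{End}(Y)$ by conjugation.

For $x\in\mathcal M_Y$, the operator $x^\Phi$ acts only on $\mathcal H$ and $Y$. Conjugating it by an implementer of $a$ has the same effect as letting $a^{-1}$ act on $\operatorname{End}(Y)$. So
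$$(J_ixJ_i)^\Phi=\operatorname{Ad}(w\otimes k_0^{\otimes i})\Big(\sum_{g\in K_0}\pi(g)\,\Theta_g(x^\Phi)\otimes g^{\otimes i}\Big).\tag{5.2}$$

Put $\mathcal B=J_i\mathcal M_YJ_i$. Take the slices of $\mathcal B^\Phi$ over $\mathcal H'$ and the first $i/2$ links. The operators $g^{\otimes i/2}$ are linearly independent. So, up to conjugation by $k_0^{\otimes i/2}$, these slices span
$$\bigoplus_g\ g^{\otimes i/2}\otimes\Theta_g(\operatorname{End}(Y)).$$
By Lemma 5.3(3), the ranks of the $\Theta_g$ on $\operatorname{End}(Y)$ add up to at most $\dim\operatorname{End}(Y)$.

The normalized character of $\operatorname{End}(Y)$ is $|\operatorname{tr}\rho(g)/n|^{4s}$. As $s\to\infty$ it tends to the normalized regular character. Hence, in the regular representation of $K_0$,
$$\sum_g\operatorname{rank}\Theta_g\le|K_0|.\tag{5.3}$$

**Step 3: the support is a coset.** Take traces in (5.1) and compare with (5.3). Each $\Theta_g^*\Theta_g$ must be a projection.

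Now $\Theta_1=\sum_a\|p_a\|^2a^{-1}$ is a probability distribution with $1$ in its support. The idempotent probability distribution $\Theta_1^*\Theta_1$ is uniform on a subgroup $\mathsf A$, and $\mathsf A$ contains the support of $\Theta_1$. Since $\Theta_1=\Theta_1\Theta_1^*\Theta_1$, the distribution $\Theta_1$ is itself uniform on $\mathsf A$.

So $\Sigma=k_0\mathsf A$ and $K_0=\mathsf A$, and each $u_a=|\mathsf A|^{1/2}p_a$ is unitary, with $u_1=1$. This proves property 1. Property 2 follows from $\Sigma=\Sigma^{-1}$.

**Step 4: commutativity.** All $|\mathsf A|$ elements $\Theta_g$ are nonzero, so by (5.3) each has rank one. A group algebra element of rank one in the regular representation is a multiple of a one dimensional character. Hence $u_{ga}=\psi(g,a)u_gu_a$, where $\psi(g,\cdot)$ is a character of $\mathsf A$.

Expanding $u_{hga}$ in two ways gives $\psi(hg,a)=\psi(h,a)\psi(g,a)$. This proves property 3.

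Unitarity of $J_i$ gives $\sum_ap_{ga}p_a^*=0$ for $g\ne1$. So $\psi(g,\cdot)$ is nontrivial for $g\ne1$. Thus $g\mapsto\psi(g,\cdot)$ embeds $\mathsf A$ in its character group, and $\mathsf A$ is abelian.

**Step 5: traces.** Take $s$ large enough that every $\Theta_g$ is nonzero on $\operatorname{End}(Y)$. Add an idle last site $N$, move $L_i$ to $L_N$ by (F2), and apply Lemma 4.3(3). This shows that the normalized partial trace over $L_i$ maps $\mathcal B^\Phi$ into itself. Inside the conjugation in (5.2), it becomes the partial trace over $R_{i-1}$.

So for each $x\in\mathcal M_Y$ there is $x'\in\mathcal M_Y$ such that, for every $g$,
$$\frac{\overline{\operatorname{tr}\rho(g)}}{n}\ \Theta_g(x^\Phi)\otimes1=\Theta_g(x'^\Phi)\otimes\overline{\rho(g)}.$$
Here we separated the different $g$ using the first $i-1$ links. If $g\ne1$, then $\rho(g)$ is not scalar, so both sides vanish. Choosing $x$ with $\Theta_g(x^\Phi)\ne0$ proves property 4. ∎

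## 6 The algorithm

A function $\varphi$ from a finite abelian group to the unit circle is *quadratic* if
$$\frac{\varphi(0)\varphi(x+y)}{\varphi(x)\varphi(y)}$$
is a character in each of $x$ and $y$. Products of quadratic functions are quadratic, and so are their compositions with affine maps.

On a product of groups of fixed exponent $e$, the function $\varphi/\varphi(0)$ pulls back to $\exp(\pi\mathrm i\,f(x)/e)$ on some $\mathbb Z_{2e}^{\nu}$. Here $f$ is an integer polynomial of degree at most two, determined by the values of $\varphi$ on generators and on sums of two generators. The sum of such a function over $\mathbb Z_{2e}^{\nu}$ is computable in time polynomial in $\nu$ [CCLL10].

**Lemma 6.1.** Given a planar graph $G$, one can compute in polynomial time an integer $\nu$ and a word $C$ in the gates $c_l$ and $X$ on sites $1,\dots,N$, such that
$$Z_H(G)=q^{-\nu}\,\langle\mathbf 1^{\otimes N}|\,C\,|\mathbf 1^{\otimes N}\rangle.$$

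*Proof.* Since $H^3=qH$, we may replace each edge by a path of length three. The graph is then simple. Compute a visibility representation [TT86], in which vertices are disjoint vertical segments and edges are horizontal segments that cross no vertex.

Sweep from bottom to top, giving each vertex its own site with initial vector $\mathbf 1$. Each edge joins two consecutive active vertices and contributes one gate $c_l$. The identity $X(v\otimes\mathbf 1)=\mathbf 1\otimes v$ lets us bring a fresh site to any position. Its adjoint lets us move a finished site aside before it is contracted with $\mathbf 1$. ∎

**Theorem 6.2.** If $H$ is a permutable Hadamard matrix with all diagonal entries $1$, then $\text{Pl-GH}(H)$ is computable in polynomial time.

*Proof.* The case $q=1$ is trivial. Otherwise use Lemma 6.1, with an idle site $0$ added, and pass to the second model. Each $X$ becomes a swap of two sites. Each $\mathbf 1$ becomes an arc joining the two strands of a site. Since $c_l=J_{l-1}^*J_l$, Theorem 5.5 gives
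$$c_l^\Phi=\frac1{|\mathsf A|}\sum_{a,a'\in\mathsf A}u_a^*u_{a'}\otimes(a^{-1}a')^{\otimes(l-1)}\otimes k_0a'.\tag{6.1}$$

After contraction, the whole expression is $q^\nu Z_H(G)$ times the identity on $\mathcal H'\otimes R_0$. The $u_a$ span a finite dimensional $*$-algebra. Choose an irreducible subspace $\mathcal H''\subseteq\mathcal H'$ for it, and take the normalized trace over $\mathcal H''\otimes R_0$.

We obtain a sum with two variables in $\mathsf A$ for each gate $c_l$. Up to a known constant, each term is a product of one boundary factor and one factor for each closed curve formed by the strands. The curves do not depend on the variables. We show that all these factors come from quadratic functions.

*The boundary factor.* By Theorem 5.5(3), the product of the operators $u_a^*u_{a'}$ is a quadratic phase times $u_\ell$, where $\ell$ is a homomorphism of the variables. The $u_a$ commute up to scalars. So the trace of $u_a$ on $\mathcal H''$ vanishes unless $u_a$ is scalar there. Such $a$ form a subgroup $\mathsf A_0$, on which the scalar is a quadratic function $\varphi_0$. The normalized trace of $u_\ell$ is therefore
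$$\sum_{a_0\in\mathsf A_0}[\ell=a_0]\,\varphi_0(a_0).$$

*The curves.* Every 2-cocycle on a finite abelian group is cohomologous to a bicharacter. So we may choose the lifts such that $\rho(a)\rho(a')$ is a bicharacter times $\rho(aa')$. Write $k_0=\vartheta(\bar v\otimes v)$. On $R\oplus L$ put $\tilde\rho(a)=\overline{\rho(a)}\oplus\rho(a)$, and let $\kappa$ be $\bar v\oplus v$ followed by the exchange of the two summands.

These operators preserve the bilinear pairing between $R$ and $L$. Thus a gate traversed backwards along a strand contributes its inverse. In (6.1), an element $a$ applies $\tilde\rho(a)$ to both strands of a link. The element $k_0$ applies $\kappa$ to both strands and crosses them. A closed curve therefore contributes the trace, on one summand, of a word in the operators $\tilde\rho(\cdot)^{\pm1}$ and $\kappa^{\pm1}$. The word has an even number of factors $\kappa^{\pm1}$.

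By Theorem 5.5(2), on each summand $\kappa^2$ is a constant multiple of $\tilde\rho(k_0^2)$, and $\kappa\tilde\rho(a)\kappa^{-1}$ is a multiple of $\tilde\rho(k_0ak_0^{-1})$. The latter multiple is quadratic in $a$, because its coboundary is a quotient of bicharacters. So the word reduces to a quadratic phase times $\tilde\rho(\ell)$, with $\ell$ affine in the variables. By Theorem 5.5(4), its trace is that phase times $n\,[\ell=1]$.

*The sum.* Write each indicator as an average over the characters of $\mathsf A$. Then $Z_H(G)$ is a known constant times the sum of one quadratic function over a product of polynomially many copies of $\mathsf A$, its dual group, and $\mathsf A_0$.

The algorithm needs only the finite tables describing $\mathsf A$, $\mathsf A_0$, $k_0$, $\psi$, $\varphi_0$, $\rho$ and $\kappa$. These depend on $H$ alone. From them the quadratic function can be evaluated in polynomial time, and so can its sum. ∎

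## 7 Dichotomy for matrices with nonzero trace

We now combine the results of the preceding sections.

**Theorem 7.1.** Let $M$ be a real symmetric matrix, each of whose irreducible blocks is twin-free and has nonzero trace. Then $\text{Pl-GH}(M)$ is #P-hard unless every block is, up to a simultaneous permutation of rows and columns, of the form
$$\mu\,H\otimes\mathrm{Is}(t_1)\otimes\cdots\otimes\mathrm{Is}(t_m),$$
where $\mu\ne0$, $m\ge0$, $t_i\in\mathbb R\setminus\{0,1,-1\}$, and $H$ is a permutable Hadamard matrix with all diagonal entries $1$. In that case $\text{Pl-GH}(M)$ is computable in polynomial time.

*Proof.* The problem is tractable if it is tractable for every block, and it is #P-hard if it is #P-hard for some block [CM23, §3.1]. So assume $M$ is irreducible.

If $M$ has the stated form, then
$$Z_M(G)=\mu^{|E(G)|}\,Z_H(G)\prod_iZ_{\mathrm{Is}(t_i)}(G).$$
Theorem 6.2 computes $Z_H(G)$, and the FKT algorithm computes the Ising factors.

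Conversely, suppose $\text{Pl-GH}(M)$ is not #P-hard. Theorem 3.4 gives the tensor decomposition and shows that $\text{Pl-GH}(H)$ is not #P-hard. By Theorem 4.2, $H$ is permutable. Since $\operatorname{tr}M=2^m\mu\operatorname{tr}H\ne0$, Lemma 4.4 shows that the diagonal of $H$ is constant. Replacing $(\mu,H)$ by $(-\mu,-H)$ if necessary makes the diagonal equal to $1$. ∎

**Corollary 7.2.** Let $M$ be an irreducible real symmetric $q\times q$ matrix of full rank and nonzero trace.

1. If $q$ is not of the form $2^mn^2$, then $\text{Pl-GH}(M)$ is #P-hard.
2. If $M$ is positive definite, then $\text{Pl-GH}(M)$ is #P-hard unless $M$ is, up to a permutation, a scalar multiple of a tensor product of Ising matrices.

*Proof.* In the tractable case the order of $H$ is a square, by Section 5.2. A Hadamard matrix of order greater than one is indefinite. ∎

**Remark 7.3.** The criterion can be tested on a bounded number of sites. Sections 5 and 6 use permutability only for $N$ below a computable function of $q$, for the following reasons.

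- In Lemma 5.4, the annihilator of $\mathfrak K$ is an ideal. So the dimensions of its images stop growing as soon as two consecutive ones agree, and only $i\le2q^4+2$ is needed.
- In Theorem 5.5 we have $i\le4q^4$. The bound $|K|\le2q^4$ also gives a computable upper bound below $1$ on $|\operatorname{tr}\rho(g)|/n$ for $g\ne1$, and hence a computable sufficient value of $s$.

For fixed $N$, the condition is decided by enumerating the conjugates of $\mathcal D_0$, since a commuting family of projections on a finite dimensional space is finite. So, for algebraic $M$ satisfying the hypotheses of Theorem 7.1, a terminating procedure outputs a correct verdict of "tractable" or "#P-hard".

**Remark 7.4.** The trace hypothesis was used only to obtain a nonzero diagonal entry, and to make the diagonal of $H$ constant. Among irreducible twin-free matrices with a nonzero diagonal entry, the only ones left unclassified are the products in Theorem 3.4 with $H$ permutable and $\operatorname{tr}H=0$. We leave these open, together with bipartite matrices and matrices with proportional rows.

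## References

[BDV06] J. Bichon, A. De Rijdt, S. Vaes. Ergodic coactions with large multiplicity and monoidal equivalence of quantum groups. *Comm. Math. Phys.* 262 (2006).

[BG05] A. Bulatov, M. Grohe. The complexity of partition functions. *Theoret. Comput. Sci.* 348 (2005).

[CCL13] J.-Y. Cai, X. Chen, P. Lu. Graph homomorphisms with complex values: a dichotomy theorem. *SIAM J. Comput.* 42 (2013).

[CCLL10] J.-Y. Cai, X. Chen, R. Lipton, P. Lu. On tractable exponential sums. *Frontiers in Algorithmics*, 2010.

[CF22] J.-Y. Cai, Z. Fu. Holographic algorithm with matchgates is universal for planar #CSP over Boolean domain. *SIAM J. Comput.* 51 (2022).

[ChM22] A. Chan, W. J. Martin. Quantum isomorphism of graphs from association schemes. arXiv:2209.04581.

[CM23] J.-Y. Cai, A. Maran. The complexity of counting planar graph homomorphisms of domain size 3. *STOC*, 2023.

[CM24] J.-Y. Cai, A. Maran. Polynomial and analytic methods for classifying complexity of planar graph homomorphisms. arXiv:2412.17122.

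[CMY26] J.-Y. Cai, A. Maran, B. Young. Planar graph homomorphisms: a dichotomy and a barrier from quantum groups. arXiv:2601.23198.

[CT26] J.-Y. Cai, Z. Tang. Entrywise logarithmic matrix algebra and dichotomy of planar graph homomorphisms. arXiv:2610.00828.

[DG00] M. Dyer, C. Greenhill. The complexity of counting graph homomorphisms. *Random Structures Algorithms* 17 (2000).

[DR89] S. Doplicher, J. E. Roberts. A new duality theory for compact groups. *Invent. Math.* 98 (1989).

[GGJT10] L. A. Goldberg, M. Grohe, M. Jerrum, M. Thurley. A complexity dichotomy for partition functions with mixed signs. *SIAM J. Comput.* 39 (2010).

[Gro22] D. Gromada. Quantum symmetries of Hadamard matrices. arXiv:2210.02047.

[Jon89] V. F. R. Jones. On knot invariants related to some statistical mechanical models. *Pacific J. Math.* 137 (1989).

[Kas67] P. W. Kasteleyn. Graph theory and crystal physics. In *Graph Theory and Theoretical Physics*, 1967.

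[LM26] C. Liu, B. Meng. A dichotomy for planar graph homomorphisms with nonnegative weights. arXiv:2610.05412.

[MR20] L. Mančinska, D. E. Roberson. Quantum isomorphism is equivalent to equality of homomorphism counts from planar graphs. *FOCS*, 2020.

[SW94] T. Sano, Y. Watatani. Angles between two subfactors. *J. Operator Theory* 32 (1994).

[TT86] R. Tamassia, I. G. Tollis. A unified approach to visibility representations of planar graphs. *Discrete Comput. Geom.* 1 (1986).

[Val08] L. G. Valiant. Holographic algorithms. *SIAM J. Comput.* 37 (2008).

[Vic11] J. Vicary. Categorical formulation of finite-dimensional quantum algebras. *Comm. Math. Phys.* 304 (2011).

[Wat79] W. C. Waterhouse. *Introduction to Affine Group Schemes.* Springer, 1979.
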